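\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cML}{\mathcal{ML}}
\newcommand{\cQC}{\mathcal{QC}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PSL}{\mathrm{PSL}(2,\C)}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\bb}{\mathrm{b}}
\newcommand{\pp}{\mathbf{p}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\im}{Im}

\title{Bending and metric parameterizations of finitely generated Kleinian groups}
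\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A geometrically finite end of a hyperbolic $3$-manifold has three invariants: its conformal structure at infinity, and the induced metric and bending lamination of the convex core boundary facing it. We show that a hyperbolic $3$-manifold with finitely generated fundamental group is determined by its topological type, parabolic locus and ending laminations, together with any one of the three invariants on each geometrically finite end. The only exception is that of Fuchsian manifolds when bending is chosen on every end. Cusps, degenerate ends and compressible boundary are all allowed. The proof counts fixed points on the sphere at infinity. It also shows that a quasicircle is determined by the gluing map between the two boundary components of its convex hull.
\end{abstract}

\maketitle

\section{Introduction}

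We study complete oriented hyperbolic $3$-manifolds $\HH^3/\Gamma$ with finitely generated, non-abelian fundamental group. The group $\Gamma$ splits the sphere at infinity $S^2$ into the limit set $\Lambda(\Gamma)$ and the domain of discontinuity $\Omega(\Gamma)$, which we assume to be nonempty. The \emph{conformal boundary} $\Omega(\Gamma)/\Gamma$ is of finite type \cite{Ahl} and has one component for each geometrically finite end. Each component faces a boundary component of the convex core, which is a hyperbolic surface bent along a measured lamination \cite{Thu,EM}. A geometrically finite end thus has a conformal structure $\mm$, an \emph{induced metric} $\II$ and a \emph{bending lamination} $\bb$. We call $\Gamma$ \emph{Fuchsian} if $\Lambda(\Gamma)$ is contained in a round circle.

Fix such a group $\Gamma_0$, with conformal boundary $\Sigma$, and let $\cQC(\Gamma_0)$ be its space of marked quasi-conformal deformations. By the ending lamination theorem (\cite{BCM}, and \cite{Bow} for compressible ends), it contains every hyperbolic structure on $\HH^3/\Gamma_0$ with the same parabolic locus and ending laminations. By the work of Ahlfors, Bers, Kra, Maskit and Sullivan, the map
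\begin{equation}\label{eq:bers}
\mm\colon\cQC(\Gamma_0)\to\cT(\Sigma)
\end{equation}
is a homeomorphism \cite[\S5.3]{MT}. Two conjectures attributed to Thurston say that $\bb$ and $\II$ determine the structure as well.

For geometrically finite groups, the image of $\bb$ was found by Bonahon--Otal \cite{BO} and Lecuire \cite{Lec06}. Uniqueness was first proved for rational laminations \cite{BO}, near the Fuchsian locus \cite{Bon} and for punctured tori \cite{Ser}. Dular and Schlenker proved it for non-Fuchsian convex co-compact groups \cite{DS24}, and Dular for non-Fuchsian geometrically finite groups \cite{Dul26}. Less is known when some end is degenerate. For closed surface groups, Baba and Ohshika found the image of $\bb$ \cite{BaO}. If the top end of such a group is geometrically finite without cusps, Dular showed that the top bending lamination and the bottom end invariants determine the group \cite{Dul25}. The general case is left open in \cite{Dul25} and \cite{Dul26}.

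For the induced metric, Dular and Schlenker have recently settled the convex co-compact case \cite{DS26}. Mixed data were studied by Chen--Schlenker for smooth convex boundaries \cite{CS}, and by Mesbah, who obtained existence results with a metric on one side and a bending lamination on the other \cite{Mes}.

Our main result covers all finitely generated groups and all mixtures of the three invariants.

\begin{thmintro}\label{thm:main}
Let $\Gamma_0$ be a finitely generated, torsion-free, non-elementary Kleinian group with nonempty conformal boundary $\Sigma$. Write $\Sigma=\Sigma_\mm\sqcup\Sigma_\II\sqcup\Sigma_\bb$, where each part is a possibly empty union of components. Consider the map
$$\Phi=\mm\times\II\times\bb\colon\cQC(\Gamma_0)\longrightarrow\cT(\Sigma_\mm)\times\cT(\Sigma_\II)\times\cML(\Sigma_\bb)$$
recording the conformal structure on $\Sigma_\mm$, the induced metric on $\Sigma_\II$ and the bending lamination on $\Sigma_\bb$.

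If $\Sigma_\bb\neq\Sigma$, then $\Phi$ is a homeomorphism onto an open subset. If $\Sigma_\bb=\Sigma$, the same holds for its restriction to the non-Fuchsian structures.
\end{thmintro}

The map of \cite{Dul25} is the case where $\Gamma_0$ is a closed surface group, $\Sigma_\bb$ is a closed top component and $\Sigma_\II=\emptyset$. As far as we know, Theorem~\ref{thm:main} is new for bending laminations in the remaining geometrically infinite cases, and for induced metrics in the presence of cusps or degenerate ends. The mixture of $\II$ and $\bb$ appears to be new even for quasi-Fuchsian groups.

\begin{corintro}\label{cor:image}
\leavevmode
\begin{enumerate}
\item If $\Sigma_\bb=\emptyset$, then $\Phi$ is a homeomorphism onto $\cT(\Sigma)$. In particular, the induced metric on the boundary of the convex core parameterizes $\cQC(\Gamma_0)$.
\item If $\Gamma_0$ is a closed surface group, with any parabolic locus and ending laminations, then $\bb$ maps the non-Fuchsian part of $\cQC(\Gamma_0)$ homeomorphically onto the set of laminations determined in \cite{BaO}.
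\end{enumerate}
\end{corintro}

Our argument for induced metrics uses no group action. The convex hull of a quasicircle $\Lambda$ is bounded by two surfaces $S^\pm$, each isometric to $\HH^2$ and with ideal boundary $\Lambda$. Comparing the two gives a \emph{gluing map} of $\partial\HH^2$. Bonsante, Danciger, Maloni and Schlenker proved that every quasi-symmetric homeomorphism is a gluing map \cite{BDMS}. We prove the corresponding uniqueness. See \cite{LLR,Zha} for the rigidity of other non-compact convex sets.

\begin{thmintro}\label{thm:quasicircle}
Let $\Lambda,\Lambda'$ be quasicircles, and let $\psi^\pm\colon S^\pm\to S'^\pm$ be orientation-preserving isometries between the boundary components of their convex hulls. If $\psi^+$ and $\psi^-$ induce the same map $\Lambda\to\Lambda'$, then they are restrictions of one element of $\PSL$.
\end{thmintro}

\subsection{Outline of the proof}
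The map $\Phi$ is continuous between manifolds of equal dimension, so the issue is injectivity. The proofs in \cite{DS24,Dul25,Dul26,DS26} approximate the map by others already known to be injective. We compare two structures directly, and use neither those results nor any properness theorem.

Two structures with the same image are conjugate by a homeomorphism $F$ of $S^2$. For each $g\in\PSL$, the fixed points of $gF$ have total index $2$. We show that every component of the domain of discontinuity contributes a non-negative amount. If the structures differ, we then find $g$ for which the total is at least $3$.

This scheme is the one He and Schramm used for circle domains and circle packings \cite{HS}. Merenkov applied it to quasi-symmetric maps of Schottky sets \cite{Mer}, and Mishchenko to thin configurations of overlapping disks with equal angles \cite{Mis}. Mishchenko's index theorem is the closest precedent for Proposition~\ref{prop:bending}.

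\subsection{Strategy for injectivity}
There are four ingredients.
\begin{enumerate}[label=\Roman*.]
\item The conjugacy $F$ can be adapted to the invariant prescribed on each end, and for almost every $g$ the map $gF$ has no fixed point on the limit set (\S\ref{sec:conjugacies}).
\item A component with prescribed induced metric has non-negative index. Unless the isometry is the restriction of a M\"obius map, this index is at least $3$ for an open set of $g$ (\S\ref{sec:metric}).
\item A component with prescribed bending has non-negative index, and this can be localized (\S\ref{sec:bending}).
\item If a suitable element has different translation lengths in the two groups, then its conjugates produce three attracting fixed points (\S\ref{sec:injectivity}).
\end{enumerate}
On a component with prescribed conformal structure the index is non-negative because $gF$ is holomorphic. Section~\ref{sec:background} gathers the background, and all three statements are deduced in Section~\ref{sec:injectivity}.

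\subsection{Further directions}
We do not determine the image of $\Phi$ for general $\Gamma_0$ when $\Sigma_\bb\neq\emptyset$. Nor do we prove infinitesimal rigidity, which is known for non-Fuchsian convex co-compact groups \cite{DS26}. Our treatment of bending uses the group action, so it does not give a bending analogue of Theorem~\ref{thm:quasicircle}.

\section{Background}\label{sec:background}

General references are \cite{Thu,EM,MT}. Kleinian groups are assumed to be as in Theorem~\ref{thm:main}. The limit set $\Lambda$ of such a group has zero area \cite{Ago,CG,Can}. The fixed point pairs of loxodromic elements are dense in $\Lambda\times\Lambda$, and the action on $\Lambda\times\Lambda$ is topologically transitive \cite{Ebe}.

A point of $\cQC(\Gamma_0)$ is a Kleinian group with a quasi-conformal conjugacy from $\Gamma_0$, up to M\"obius maps and equivariant homotopy on $\Omega(\Gamma_0)$. We view $S^2=\C P^1$ as the boundary of the ball model, with centre $o$, and measure distances on it in the Euclidean metric. A \emph{disk} is an open round disk unless stated otherwise.

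\subsection{Domes}
Let $\Omega\subset S^2$ be a domain whose complement $X$ has at least three points, and let $C\subset\HH^3$ be the convex hull of $X$. The \emph{dome} of $\Omega$ is $S=\partial C$, with its path metric. If $C$ is two-dimensional, $S$ is understood to be its double. The dome is a complete hyperbolic surface, and $\widehat S=S\cup X$ is a topological sphere.

The nearest point retraction $r\colon(\HH^3\cup S^2)-C\to\widehat S$ is continuous and is the identity on $X$. At distance at least $d$ from $C$, it multiplies lengths of paths by at most $1/\cosh d$. We orient $\widehat S$ so that $r\colon S^2\to\widehat S$ has degree one.

\begin{theorem}[Sullivan, Epstein--Marden \cite{EM}, Bridgeman--Canary \cite{BC}]\label{thm:sullivan}
If the injectivity radius of $S$ is at least $\nu>0$, there is a conformally natural $K(\nu)$-quasi-conformal homeomorphism $\Omega\to S$ admitting a bounded homotopy to $r$. In particular it extends by the identity on $X$.
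\end{theorem}

If $\Omega$ is a component of $\Omega(\Gamma)$, with stabilizer $\Gamma_\Omega$, then $S/\Gamma_\Omega$ is the corresponding boundary component of the convex core. It has finite area, and $r$ induces the homotopy equivalence $\Omega/\Gamma_\Omega\to S/\Gamma_\Omega$ by which it is marked. Its bending lamination is compact, and $r$ is conformal near the punctures. The maps $\II$ and $\bb$ are continuous on $\cQC(\Gamma_0)$, by Keen and Series \cite{KS}; see also \cite{Lec08} and \cite[\S3]{Dul25}.

\subsection{Marked disks}
A \emph{marked disk} $(D,\ell)$ is a disk $D$ with an oriented geodesic $\ell$ of its hyperbolic metric, going from $x$ to $y$. Its \emph{arc} is the positively oriented arc of $\partial D$ from $x$ to $y$. Its \emph{cap} is the closed region between $\ell$ and the arc, which lies to the right of $\ell$. The \emph{width} of $\ell$ is $|x-y|$, and $-\ell$ denotes $\ell$ with the opposite orientation.

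A \emph{frame} for $(D,\ell)$ is a basis $(s_1,s_2)$ of $\C^2$ of determinant $1$ such that $\zeta\mapsto[s_1+\zeta s_2]$ sends the upper half-plane to $D$, $0$ to $x$ and $\infty$ to $y$. The cap is then the first quadrant. The other frames are $(cs_1,c^{-1}s_2)$ with $c\in\R^*$, and $(s_2,-s_1)$ is a frame for $(D,-\ell)$. The \emph{rotation} by $\theta$ about $\ell$ is the M\"obius map $\zeta\mapsto e^{-i\theta}\zeta$. It changes the frame to $(e^{i\theta/2}s_1,e^{-i\theta/2}s_2)$.

\subsection{Leaves and faces}\label{sec:leaves}
Let $\Omega$ be a component of $\Omega(\Gamma)$, with $\Gamma$ non-Fuchsian. We recall its stratification \cite{EM,KP}. For $z\in\Omega$, the support plane at $r(z)$ orthogonal to the ray towards $z$ bounds a disk $D(z)\subset\Omega$ containing $z$. This disk depends continuously on $z$.

The level sets of $z\mapsto D(z)$ are the \emph{strata}. The stratum of $D$ is the hyperbolic convex hull in $D$ of its set of \emph{vertices} $\partial D\cap\Lambda$, and $r$ maps it onto the convex hull of these vertices in $\HH^3$. Two-dimensional strata are \emph{faces}. One-dimensional strata and sides of faces are \emph{leaves}. An oriented leaf thus defines a marked disk.

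The leaves form a lamination of $\Omega$, which is the preimage under $r$ of the bending lines. A non-isolated bending line has one leaf as its preimage. The isolated ones are locally finite, and the preimage of one with weight $\theta$ is a \emph{lune} of angle $\theta$, foliated by leaves. The bending measure, spread over each lune as the angle, is a transverse measure without atoms.

Let $\tau$ be a short arc transverse to the leaves, going from a leaf $\ell_0$ to a leaf $\ell_1$, with disks $D_0$ and $D_1$. Orient the leaves so that $\tau$ crosses them from left to right. Developing the dome isometrically into $D_0$, starting from $\ell_0$, sends each leaf $\lambda$ crossing $\tau$ to an oriented geodesic $\widehat\lambda$ of $D_0$. The arcs of these geodesics decrease along $\tau$. The dome is recovered from this picture by bending, in the following sense.

\begin{proposition}[Epstein--Marden {\cite[Chapters 1 and 3]{EM}}]\label{prop:approx}
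Let $\ell_0=\lambda_0,\lambda_1,\dots,\lambda_n=\ell_1$ be leaves in order along $\tau$. Let $\theta_j$ be the measure between $\lambda_{j-1}$ and $\lambda_j$, and let $R_j$ be the rotation by $\theta_j$ about $\widehat\lambda_j$. Then $R_1\cdots R_n(D_0,\widehat\ell_1)$ tends to $(D_1,\ell_1)$ as $\max\theta_j\to0$.
\end{proposition}

\subsection{Fixed point index}
Let $U\subset S^2$ be open, and let $f\colon\overline U\to S^2$ be continuous without fixed points on $\partial U$. The index $\ind(f,U)$ is the intersection number of the graph of $f$ with the diagonal \cite[Chapter VII]{Dol}. It is additive over partitions of the fixed set into compact pieces, and invariant under homotopies without fixed points on $\partial U$. It equals $1$ if $\overline U$ is a closed topological disk mapped into $U$, and it is non-negative if $f$ is holomorphic on $U$. For an orientation-preserving homeomorphism, $\ind(f^{-1},f(U))=\ind(f,U)$.

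Two maps $u,v$ between oriented $2$-spheres have algebraic coincidence number $\deg u+\deg v$. In particular $\ind(f,S^2)=1+\deg f$.

Finally, let $U$ be a Jordan domain, and let $\sigma,\sigma'$ be continuous sections of $\C^2-\{0\}\to S^2$ over $\overline U$ and $f(\overline U)$. Then
\begin{equation}\label{eq:winding}
2\pi\ind(f,U)=\text{the change of }\arg\det\big(\sigma(z),\sigma'(f(z))\big)\text{ along }\partial U.
\end{equation}

\section{Conjugacies}\label{sec:conjugacies}

Let $F$ be an orientation-preserving homeomorphism of $S^2$, and let $\Omega'=F(\Omega)$. Primes denote objects attached to $\Omega'$. We say that $F$ is \emph{isometric on $\Omega$} if there is an isometry $\psi\colon S\to S'$ which extends by $F|_X$ to an orientation-preserving homeomorphism $\widehat S\to\widehat S'$. In the setting of \S\ref{sec:leaves}, we say that $F$ \emph{preserves bending on $\Omega$} if it maps the leaves of $\Omega$ onto those of $\Omega'$, with their transverse measure. It then maps faces to faces, and vertices to vertices in the same cyclic order.

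\begin{proposition}\label{prop:conjugacy}
Let $\Gamma,\Gamma'\in\cQC(\Gamma_0)$ have the same image under $\Phi$, and let $\phi$ be the quasi-conformal conjugacy given by their markings. If $\Sigma_\bb\neq\emptyset$, assume that neither is Fuchsian. Then there is a conjugacy $F\colon S^2\to S^2$, equal to $\phi$ on $\Lambda$ and equivariantly homotopic to $\phi$ on $\Omega(\Gamma)$, with the following properties:
\begin{enumerate}
\item $F$ is conformal on the components over $\Sigma_\mm$;
\item $F$ is isometric on the components over $\Sigma_\II$, with $\psi\circ r$ equivariantly homotopic to $r'\circ F$;
\item $F$ preserves bending on the components over $\Sigma_\bb$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first choose a homeomorphism $\varphi$ between the conformal boundaries, in the homotopy class of $\phi$ and quasi-conformal near the punctures. On $\Sigma_\mm$ take the conformal one.

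On $\Sigma_\II$ take $j'^{-1}\circ\psi\circ j$. Here $\psi$ is the isometry between the convex core boundaries, and $j,j'$ are diffeomorphisms homotopic to $r,r'$ and equal to them near the punctures.

On $\Sigma_\bb$ we use the standard fact that the geodesic representatives of a measured lamination for two hyperbolic metrics are ambiently isotopic. This gives a homeomorphism between the convex core boundaries that matches the bending laminations, and we may take it quasi-conformal near the cusps. The retraction only collapses an annulus onto each closed leaf. So the homeomorphism lifts through $r$ and $r'$, preserving the angle coordinate in these annuli.

The geodesic homotopy from the identity to $\phi^{-1}\varphi$ has tracks of bounded hyperbolic length. This is clear on compact sets. Near the punctures it holds because a quasi-conformal self-map of $\HH^2$ fixing the boundary has bounded displacement. The hyperbolic density of $\Omega(\Gamma)$ tends to infinity at $\Lambda$, so the lift of $\phi^{-1}\varphi$ extends continuously by the identity on $\Lambda$. Composing with $\phi$ gives $F$.

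The lifts of $j,j'$ are at bounded distance from $r,r'$. Hence they extend by the identity to homeomorphisms $S^2\to\widehat S$ and $S^2\to\widehat S'$, which proves (2).
\end{proof}

\begin{lemma}\label{lem:null}
Let $Y$ be $S^2$ or $\HH^3$, of dimension $d$, and let $Z\subset Y\times Y$ have zero $d$-dimensional Hausdorff measure. For almost every $g\in\PSL$, there is no $(x,y)\in Z$ with $gy=x$.
\end{lemma}

\begin{proof}
The set $\{(x,y,g):gy=x\}$ is a smooth bundle over $Y\times Y$ with fibres of dimension $6-d$. Its part over $Z$ has zero $6$-dimensional measure, and so does the projection of that part to $\PSL$.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $\phi$ be a quasi-conformal homeomorphism of $S^2$, and let $\Lambda$ be a compact set of zero area. For almost every $g\in\PSL$, the map $g\phi$ has no fixed point in $\Lambda$.
\end{proposition}

\begin{proof}
Cover $\Lambda$ by disks $U_j$ of radius $\epsilon$, centred on $\Lambda$, with overlap bounded independently of $\epsilon$. By quasi-symmetry, $(\operatorname{diam}\phi(U_j))^2$ is at most a constant times the area of $\phi(U_j)$. Since $\Lambda$ and $\phi(\Lambda)$ have zero area,
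$$\sum_j\Big((\operatorname{diam}U_j)^2+(\operatorname{diam}\phi(U_j))^2\Big)\longrightarrow0\quad\text{as }\epsilon\to0.$$
So Lemma~\ref{lem:null} applies to the graph of $\phi|_\Lambda$.
\end{proof}

\section{Induced metrics}\label{sec:metric}

No group is involved in this section.

\begin{proposition}\label{prop:metric}
Let $F$ be isometric on $\Omega$, with isometry $\psi$.
\begin{enumerate}
\item For every $g\in\PSL$, we have $\ind(gF,\Omega)\geq0$ whenever this index is defined.
\item Either $\psi$ is induced by an element of $\PSL$ sending $\Omega$ to $\Omega'$, or there is a nonempty open set of $g$ for which $\ind(gF,\Omega)\geq3$ whenever this index is defined.
\end{enumerate}
\end{proposition}

The map $f=gF$ is again isometric on $\Omega$, with isometry $g\psi$. Call $p\in S$ a \emph{positive contact} for $g$ if $g\psi(p)\notin C$ and $r(g\psi(p))=p$. This means that $g\psi(p)$ lies on an open outward normal ray of $C$ at $p$. Call $p$ a \emph{negative contact} if $p$ lies on an open outward normal ray of $gC'$ at $g\psi(p)$.

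Near a positive contact $p$, the map $r\circ g\psi$ is a strict contraction of $S$. It sends a small closed disk about $p$ into its interior. Hence the contact is isolated, and every element close to $g$ has a positive contact close to $p$. The same holds for negative contacts, by symmetry.

\begin{lemma}\label{lem:contacts}
Suppose that $f=gF$ has no fixed point on $\partial\Omega$, and that $g\psi(p)\neq p$ in $\HH^3$ for all $p\in S$. Then $\ind(f,\Omega)=n_++n_-$, where $n_\pm$ are the numbers of positive and negative contacts.
\end{lemma}

\begin{proof}
We may assume that $g$ is the identity. For $p\in S$, let $\xi_-(p)$ and $\xi_+(p)$ be the initial and final points of the oriented geodesic passing through $p$ and then $\psi(p)$. For $x\in X$, put $\xi_-(x)=x$ and $\xi_+(x)=f(x)$. The maps $\xi_\pm\colon\widehat S\to S^2$ are continuous, because $f$ has no fixed point on $\partial\Omega$.

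Let $e=\ind(f,S^2-\overline\Omega)$. The coincidences of $\xi_-$ and $\xi_+$ are the fixed points of $f$ in $X$, so
\begin{equation}\label{eq:degrees}
\deg\xi_-+\deg\xi_+=e.
\end{equation}

Consider $r\circ\xi_+\colon\widehat S\to\widehat S$. Its fixed points in $X$ are those of $f$, and it agrees with $f$ near them. Its fixed points in $S$ are the positive contacts, which are therefore finite in number.

For $q$ near a positive contact, slide $\xi_+(q)$ back to $\psi(q)$ along their geodesic. The moving point stays outside $C$, and whether it retracts to $q$ does not depend on its position. So $r\circ\xi_+$ has the same local index as the contraction $r\circ\psi$, namely $1$. Therefore
$$1+\deg\xi_+=n_++e.$$
Exchanging the two domes gives $1+\deg\xi_-=n_-+e$, since $\widehat S\to\widehat S'$ has degree one. Adding these and using \eqref{eq:degrees}, we get $n_++n_-=2-e=\ind(f,\Omega)$.
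\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:metric}]
The graph of $\psi$ is a Lipschitz image of a surface. By Lemma~\ref{lem:null}, the second hypothesis of Lemma~\ref{lem:contacts} holds for almost every $g$. The index is locally constant in $g$ on the open set where it is defined, so (1) follows.

For (2), suppose first that $\psi$ preserves the distance $d$ of $\HH^3$. Then it is induced by an isometry of $\HH^3$. If $S$ is not contained in a plane, this isometry maps convex side to convex side, so it preserves orientation because $\psi$ does. If $S$ is contained in a plane, choose the extension that preserves orientation. In both cases it sends $\Omega$ to $\Omega'$.

Otherwise it suffices to find one $g$ with three distinct contacts. Choose $p_1,p_2,p_3\in S$, distinct in $\HH^3$, such that $\psi$ changes one of their mutual distances. Choose outward normal rays $c_j$ of $C$ at $p_j$, and $c'_j$ of $C'$ at $\psi(p_j)$, parameterized by length. For $t\in\R$ put
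$$y_j(t)=c_j(\max(t,0)),\qquad y'_j(t)=c'_j(\max(-t,0)).$$
The three rays $c_j$ have distinct endpoints at infinity, and so do the rays $c'_j$. Hence, uniformly on $\R^2$,
$$G_{jk}(t_j,t_k):=d\big(y_j(t_j),y_k(t_k)\big)-d\big(y'_j(t_j),y'_k(t_k)\big)=t_j+t_k+O(1).$$
Thus $(G_{12},G_{13},G_{23})\colon\R^3\to\R^3$ is a bounded perturbation of an invertible linear map. By Brouwer's theorem it has a zero $(t_1,t_2,t_3)$, which is not the origin. The two triangles are then congruent, so some $g\in\PSL$ satisfies $gy'_j(t_j)=y_j(t_j)$ for all $j$. Each $p_j$ with $t_j\neq0$ is a contact for $g$.

If only $t_1$ vanishes, move $g$ slightly so that $g\psi(p_1)$ lies on the open ray $c_1$. The other two contacts persist.

Suppose that $t_1=t_2=0$. Moving along an outward normal increases the distance to every point of the convex set, so $G_{12}(\eta,0)>0>G_{12}(0,-\eta)$ for $\eta>0$. Hence $G_{12}$ has zeros $(u_1,u_2)$ arbitrarily close to the origin with $u_1>0>u_2$. Move $g$ slightly so that $gy'_j(u_j)=y_j(u_j)$ for $j=1,2$. Then $p_1$ and $p_2$ are contacts, and the third one persists.
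\end{proof}

\section{Bending}\label{sec:bending}

This section proves the following statement. Its hypothesis on $O$ is empty when $O=S^2$.

\begin{proposition}\label{prop:bending}
Let $f$ be an orientation-preserving homeomorphism of $S^2$ conjugating two non-Fuchsian Kleinian groups $\Gamma$ and $\Gamma'$. Suppose that $f$ preserves bending on a component $\Omega$ of $\Omega(\Gamma)$ and has no fixed point on $\Lambda$. Let $O\subset S^2$ be open. Suppose that there is $\eta>0$ such that, for $z\in\Omega$, the disks $D(z)$ and $D'(f(z))$ are at distance at least $\eta$ whenever $\overline{D(z)}$ meets $\partial O$. Then $\ind(f,\Omega\cap O)\geq0$.
\end{proposition}

We will cover the fixed points by finitely many cells, glued along leaves. To each such oriented leaf we attach a number $n(\ell)$, with $n(-\ell)=-n(\ell)$. The index in a cell will be at least the sum of these numbers over its boundary.

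\subsection{Pairs of disks}
A \emph{pair} $\pp$ consists of two marked disks $(D,\ell)$ and $(D',\ell')$. Choose frames, and define a $2\times2$ matrix $M=A+iB$, with $A$ and $B$ real, by
$$M_{jk}=\det(s_j,s'_k).$$
Then $\det M=1$. We also view $A$ and $B$ as bilinear forms on $V\times V'$, where $V=\R s_1+\R s_2$ and $V'=\R s'_1+\R s'_2$. These oriented planes depend only on the disks, and their projectivizations are $\partial D$ and $\partial D'$.

Call $\pp$ \emph{regular} if all $B_{jk}$ are nonzero, $\det B\neq0$ and $M_{12}/M_{21}\notin\R$. This is an open condition. Any pair becomes regular when almost any element of $\PSL$ is applied to its second member. For regular pairs we define a determination $w(\pp)$ of $\arg(M_{22}/M_{11})$, the \emph{flux}, in two cases.

\smallskip
\emph{The case $\det B<0$.} For $\zeta\notin\R$, let $\{\zeta\}\in(0,\pi)$ be its argument modulo $\pi$. Let $2N$ be the number of sign changes in the cyclic sequence $B_{11},B_{12},B_{22},B_{21}$. Put
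\begin{equation}\label{eq:wminus}
w(\pp)=w^-:=\{M_{22}\}-\{M_{11}\}-\pi N.
\end{equation}
Counting sign changes in this way is suggested by the discrete Lyapunov functions of cyclic systems \cite{MPS}.

\smallskip
\emph{The case $\det B>0$.} Here $\det A=1+\det B>0$, so we can identify $V$ and $V'$ with $\R^2$, preserving orientations, in such a way that $A$ is the area form. The equation $\im\det M=0$ then says that $B$ is symmetric. Since it is definite, we may also assume that $B$ is $q$ times the Euclidean product, with $q\neq0$. For unit vectors with angular coordinates $\theta,\theta'$ we get
$$\det(s,s')=E(\theta'-\theta),\qquad E(u)=\sin u+iq\cos u.$$
The argument of $E$ is strictly monotone, and $E(u+\pi)=-E(u)$.

Let $\alpha,\alpha'\in(0,\pi)$ be the angles from $s_1$ to $s_2$ and from $s'_1$ to $s'_2$. They are determined by $M$, continuously. Each $M_{jk}$ is a positive multiple of $E(u_{jk})$, where
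\begin{equation}\label{eq:angles}
u_{12}-u_{11}=u_{22}-u_{21}=\alpha',\qquad u_{11}-u_{21}=u_{12}-u_{22}=\alpha.
\end{equation}
In particular $M_{22}/M_{11}$ is never a negative real number, and $\alpha+\alpha'=\pi$ exactly when $M_{12}/M_{21}\in\R$. Let $\chi=1$ if $\alpha+\alpha'>\pi$, and $\chi=0$ otherwise. With $\Arg$ taking values in $(-\pi,\pi)$, put
\begin{equation}\label{eq:wplus}
w(\pp)=w^+:=\Arg(M_{22}/M_{11})-2\pi\chi.
\end{equation}

\smallskip
The flux does not depend on the frames, and it is continuous on the set of regular pairs.

Let $h$ be an orientation-preserving homeomorphism between the two arcs of $\pp$, without fixed points. Represent $z$ and $h(z)$ by non-negative combinations $s$ of $s_1,s_2$ and $s'$ of $s'_1,s'_2$. Let $W(\pp,h)$ be the change of $\arg\det(s,s')$ as $z$ runs along the arc.

\begin{lemma}\label{lem:flux}
\leavevmode
\begin{enumerate}
\item If $\pp$ is regular, then $W(\pp,h)\geq w(\pp)$.
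\item Cut each of $\partial D$ and $\partial D'$ into $n\geq2$ arcs, matched in cyclic order, and suppose that the resulting pairs $\pp_1,\dots,\pp_n$ are regular. Then $\sum_j w(\pp_j)\geq-2\pi$, with equality if $n=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\det B<0$. The zero set of $B$ in $\partial D\times\partial D'$ is the graph of
$$\zeta'=-\frac{B_{11}+B_{21}\zeta}{B_{12}+B_{22}\zeta}.$$
This map reverses orientation, since its derivative has the sign of $\det B$. Its graph crosses the boundary of the product of the two arcs $2N$ times, so it meets this rectangle in $N$ decreasing curves. The graph of $h$ crosses each of them exactly once.

Thus $\det(s,s')$ crosses the real axis $N$ times. The number $W-\{M_{22}\}+\{M_{11}\}$ is a sum of $N$ terms $\pm\pi$, which gives (1). In (2) the terms $\{\cdot\}$ cancel. The numbers $N$ add up to $2$, because an orientation-preserving and an orientation-reversing homeomorphism between circles agree at exactly two points.

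Suppose that $\det B>0$. Then $W=\Arg(M_{22}/M_{11})$, since $|u_{22}-u_{11}|<\pi$. This gives (1). In (2) we have $\sum\alpha_j=\sum\alpha'_j=\pi$, so the terms $\Arg$ add up to zero. At most one $j$ satisfies $\alpha_j+\alpha'_j>\pi$, and exactly one does if $n=2$.
\end{proof}

The next lemma is where the equality of bending angles is used.

\begin{lemma}\label{lem:rotation}
Let $\pp^t$ be obtained by rotating both marked disks of $\pp$ by the same angle $t$ about their geodesics. If $\theta\geq0$ and both $\pp$ and $\pp^\theta$ are regular, then $w(\pp^\theta)+2\theta\geq w(\pp)$.
\end{lemma}

\begin{proof}
The rotation multiplies $M_{11}$ by $e^{it}$ and $M_{22}$ by $e^{-it}$, and leaves $M_{12}$ and $M_{21}$ unchanged. So $w(\pp^t)+2t$ is locally constant, except at the finitely many times in $(0,\theta)$ when $B_{11}B_{22}$ or $\det B$ vanishes. These two quantities do not vanish together, as $B_{12}B_{21}\neq0$. We check that every jump is non-negative.

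Suppose that $B_{11}B_{22}=0$ at time $t_0$. If $\det B>0$, then \eqref{eq:wplus} is continuous at $t_0$. If $\det B<0$, then each vanishing entry makes $\{M_{22}\}-\{M_{11}\}$ jump by $+\pi$ and changes $N$ by at most $1$. The jump of \eqref{eq:wminus} is therefore non-negative.

Suppose that $\det B=0$ at time $t_0$. Near $t_0$ the signs of the $B_{jk}$ are constant, and $B_{11}B_{22}$ has the same sign as $B_{12}B_{21}$. The expression $w^-$ makes sense on both sides of $t_0$, and $w^-+2t$ is constant there. At nearby times with $\det B>0$ we have
$$w^+-w^-=\pi(\nu+N-2\chi),$$
where the integer $\nu$ is defined by $\Arg(M_{22}/M_{11})=\{M_{22}\}-\{M_{11}\}+\pi\nu$.

If $B_{11}B_{22}>0$, then $\nu=0$, and $u_{11},u_{22}$ lie in one interval $J$ between consecutive zeros of the cosine. By \eqref{eq:angles} there are two possibilities. Either $u_{12},u_{21}\in J$, and then $N=\chi=0$. Or they lie on opposite sides of $J$, and then $N=2$ and $\chi=1$. In both cases $w^+=w^-$.

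If $B_{11}B_{22}<0$, then $N=1$, and $\nu=\pm1$ is the sign of
$$\im(\overline{M_{11}}M_{22})=A_{11}B_{22}-B_{11}A_{22}=\frac{d}{dt}\det B.$$
The function $\det B$ is analytic in $t$. If it is positive just before $t_0$, then $\nu=-1$ there, and $w^+\leq w^-$. If it is positive just after $t_0$, then $\nu=1$ there, and $w^+\geq w^-$. Again the jump is non-negative.
\end{proof}

\subsection{Cells}
We return to the setting of Proposition~\ref{prop:bending}. The first lemma will let us ignore narrow sides of faces.

\begin{lemma}\label{lem:caps}
For each $\delta>0$ there is $\epsilon>0$ with the following property. If an oriented leaf $\ell$ of $\Omega$ has width less than $\epsilon$, and its arc is at most a half-circle, then the caps of $\ell$ and $f(\ell)$ have diameter less than $\delta$.
\end{lemma}

\begin{proof}
Otherwise there are leaves $\ell_n$ with widths tending to $0$ and arcs at most half-circles, such that the cap of $\ell_n^*$ has diameter at least $\delta$. Here either $\ell^*_n=\ell_n$ for all $n$, or $\ell^*_n=f(\ell_n)$ for all $n$. Stars refer to the group concerned.

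Let $q_n$ be the point closest to $o$ on the bending line of $\ell^*_n$. Then $d(o,q_n)\to\infty$. The bending lamination is compact in the quotient, so there are $\gamma_n\in\Gamma_\Omega$ such that $\gamma_n^*q_n$ stays bounded. After passing to a subsequence, $\gamma_n\ell_n$ converges to a leaf $\ell$ and $\gamma'_nf(\ell_n)$ to $f(\ell)$, together with their disks and caps. We may also assume that $\gamma_no\to\xi\in\Lambda$. Then $\gamma'_no\to f(\xi)$, because $f$ is a conjugacy.

The point $\xi^*$ is not an endpoint of $\ell^*$, since the projections $\gamma^*_nq_n$ of $\gamma^*_no$ stay bounded. It belongs to the cap of $\ell^*$, since otherwise the visual diameter of the cap of $\gamma_n^*\ell^*_n$ from $\gamma^*_no$ would tend to $0$. Being a limit point, it lies in the interior of the arc of $\ell^*$. So $\xi^*$ is a vertex of a face which has $\ell^*$ as a side and lies to its right.

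This property is preserved by $f$ and $f^{-1}$. Hence $\xi$ lies in the interior of the arc of $\ell$. The orthogonal projection of $\gamma_no$ to the support plane of $\gamma_n\ell_n$ tends to $\xi$. So, for large $n$, the projection of $o$ to the support plane of $\ell_n$ lies strictly on the same side of the bending line as the arc. This says that the arc is longer than a half-circle, a contradiction.
\end{proof}

Call a leaf \emph{special} if it is a side of a face, or if it lies in a lune at a rational angle from one of its sides. There are countably many special leaves.

Given a transversal $\tau$ from $\ell_0$ to $\ell_1$ as in \S\ref{sec:leaves}, the corresponding \emph{strip} is the union of $\ell_0$, $\ell_1$ and the strata meeting the interior of $\tau$. It is \emph{thin} if $\tau$ is short. The leaves of a thin strip are then close to one another as marked disks, and its transverse measure is small.

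The widths of the leaves form a set of measure zero. Indeed, the bending lines meet a transversal of the dome in a null set, and their endpoints are Lipschitz functions of the intersection point.

\begin{lemma}\label{lem:cells}
Suppose that $\epsilon>0$ is not the width of a leaf. There is a finite family of \emph{cells} with disjoint interiors and the following properties.
\begin{enumerate}
\item Each cell is either a face whose vertex set has diameter greater than $\epsilon$, or a strip whose transversal crosses only leaves of width greater than $\epsilon$. The strips can be taken arbitrarily thin.
\item Every stratum whose vertex set has diameter greater than $\epsilon$ lies in a cell.
\item Call \emph{edges} the two leaves bounding each strip, and the sides of width greater than $\epsilon$ of the other cells. The edges are special and finite in number. Each is an edge of exactly two cells, one on each side.
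\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of bending lines of width greater than $\epsilon$. They all meet a fixed ball of $\HH^3$. By the choice of $\epsilon$, the set $\mathcal K$ is compact and open in the space of bending lines.

Call a \emph{packet} the set of bending lines crossing a short geodesic arc of the dome with endpoints off the lamination. The lamination is nowhere dense, so the packets form a basis of compact open sets. A compact open subset of a packet is a finite disjoint union of packets. Hence $\mathcal K$ is a finite disjoint union of arbitrarily small packets, each of which is one isolated line or contains no isolated line.

An isolated line gives a lune, which we cut into thin strips along special leaves. Any other packet gives one thin strip, bounded by its two extreme leaves, which are sides of faces. A face inside such a strip has two sides in the packet. Its other sides have width less than $\epsilon$ if the packet is small.

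The remaining cells are the faces that are not inside a strip and whose vertex set has diameter greater than $\epsilon$. Their sides of width greater than $\epsilon$ are exactly the extreme leaves of the packets. So only finitely many of them have such a side.

Suppose that there were infinitely many without such a side. Their images in the dome would contain geodesics of width greater than $\epsilon$ accumulating on a geodesic $c$. As the faces are distinct, $c$ is a bending line, so $c\in\mathcal K$. The sides of these faces facing $c$ converge to $c$, and so eventually lie in $\mathcal K$. This is a contradiction.
\end{proof}

\subsection{The index inequality}

\begin{proof}[Proof of Proposition~\ref{prop:bending}]
For an oriented leaf $\ell$, let $\pp(\ell)$ be the pair formed by the marked disks of $\ell$ and $f(\ell)$, and write $w(\ell)=w(\pp(\ell))$.

\smallskip
\emph{Step 1: general position.} Replacing $f$ by $gf$, with $g$ close to the identity, preserves the index and the hypotheses, with a smaller $\eta$. The graph of $f$ over a leaf is rectifiable, since $f$ maps one circular arc monotonically onto another. By Lemma~\ref{lem:null}, we may assume that no special leaf contains a fixed point. We may also assume that $\pp(\ell)$ is regular for all special $\ell$.

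In each face, fix a countable set of at least two vertices containing the endpoints of all sides. We may assume that any two of them, together with their images, define a regular pair.

\smallskip
\emph{Step 2: the numbers $n(\ell)$.} A frame defines a section
$$\sigma([s_1+\zeta s_2])=\frac{s_1+\zeta s_2}{\zeta+i}$$
on a neighborhood of the closed disk. For a special oriented leaf $\ell$, let $\omega(\ell)$ be the change of $\arg\det(\sigma(z),\sigma'(f(z)))$ along $\ell$, using frames for $\pp(\ell)$. The argument of $\zeta+i$ is constant on $\ell$. It follows that $\omega(\ell)$ is independent of the frames, that $\omega(-\ell)=-\omega(\ell)$, and that $\omega(\ell)\equiv\pi+\arg(M_{22}/M_{11})$ modulo $2\pi$. Define
$$2\pi\,n(\ell)=\omega(\ell)-\pi-w(\ell).$$
By the equality case of Lemma~\ref{lem:flux}(2), we have $n(-\ell)=-n(\ell)$.

The argument of $1/(\zeta+i)$ increases by $\pi/2$ along the arc, and by $\pi$ along the whole circle. So \eqref{eq:winding} gives two formulas, for orientation-preserving homeomorphisms $h$ without fixed points on the boundary. If $h$ extends $f|_\ell$ to a map between the two caps, then
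\begin{equation}\label{eq:cap}
2\pi\ind(h,\text{cap})=W(\pp(\ell),h)+\pi-\omega(\ell).
\end{equation}
If $h$ maps $\overline D$ to $\overline{D'}$, and $\partial D$ is cut into arcs giving pairs $\pp_j$, then
\begin{equation}\label{eq:disk}
2\pi\ind(h,D)=2\pi+\sum_jW(\pp_j,h).
\end{equation}
Suppose that the closed disks of $\pp(\ell)$ are disjoint. Then the left side of \eqref{eq:cap} vanishes, so $n(\ell)\geq0$ by Lemma~\ref{lem:flux}(1). The same applies to $-\ell$. Hence
\begin{equation}\label{eq:inactive}
n(\ell)=0\quad\text{if the closed disks of $\pp(\ell)$ are disjoint.}
\end{equation}

\smallskip
\emph{Step 3: choice of the cells.} Choose $\delta>0$ such that $|f(z)-z|>2\delta$ for all $z$ within $\delta$ of $\Lambda$. Choose $\epsilon$ as in Lemma~\ref{lem:caps}, not equal to a width. The fixed points of $f$ in $\Omega$ form a compact set, whose image under $r$ is bounded in $\HH^3$. After decreasing $\epsilon$, they all lie in strata whose vertex sets have diameter greater than $\epsilon$.

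Take cells as in Lemma~\ref{lem:cells}. The leaves of width greater than $\epsilon$ form a compact family, so the thinness requirements below can be met by all strips at once. We claim that each cell $Q$ satisfies
\begin{equation}\label{eq:cell}
\ind(f,\operatorname{int}Q)\geq\sum_{\ell\text{ an edge of }Q}n(\ell),
\end{equation}
where the edges are oriented with $Q$ on their left.

\smallskip
\emph{Step 4: faces.} Let $Q$ be a face, with disk $D$. Orient its sides with $Q$ on the left, so that their caps fill the rest of $D$. Let $\ell$ be a side which is not an edge. Its arc is at most a half-circle, since otherwise the vertex set would have diameter less than $\epsilon$. By Lemma~\ref{lem:caps} and the choice of $\delta$, the caps of $\ell$ and $f(\ell)$ are disjoint.

Extend $f|_{\overline Q}$, cap by cap, to a homeomorphism $h\colon\overline D\to\overline{D'}$. By regularity the two circles are distinct. They meet in at most two points, so we can choose $h$ without fixed points on $\partial D$. All fixed points of $h$ lie in $Q$ or in the caps of the edges.

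Cut $\partial D$ at the endpoints of the edges, or at two of the chosen vertices if there are no edges. Let $\pp_j$ be the pairs given by those arcs which are not arcs of edges. Subtract \eqref{eq:cap} from \eqref{eq:disk} once for each edge, and apply Lemma~\ref{lem:flux}:
\begin{align*}
2\pi\ind(f,\operatorname{int}Q)&=2\pi+\sum_jW(\pp_j,h)+\sum_\ell\big(\omega(\ell)-\pi\big)\\
&\geq2\pi+\sum_jw(\pp_j)+\sum_\ell w(\ell)+2\pi\sum_\ell n(\ell)\ \geq\ 2\pi\sum_\ell n(\ell).
\end{align*}

\smallskip
\emph{Step 5: strips.} Let $Q$ be a strip, with its leaves oriented as in \S\ref{sec:leaves}, so that its edges are $\ell_1$ and $-\ell_0$. The entries $M_{11}$ and $M_{22}$ of $\pp(\ell_0)$ are nonzero, because $f$ has no fixed point on $\Lambda$. Choose convex neighborhoods of the four frame vectors on which the arguments of these entries vary by less than $1/10$. On the pairs with frames in these neighborhoods, let $\vartheta$ be a continuous determination of $\arg(M_{22}/M_{11})$. We take $Q$ thin enough that all pairs considered below have such frames.

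Close up $\ell_1$ and $-\ell_0$ into a loop, using two short arcs near their endpoints. Away from small neighborhoods of these endpoints, a thin strip is the rectangle between $\ell_0$ and $\ell_1$ in a flow box. Those neighborhoods contain no fixed points. So $2\pi\ind(f,\operatorname{int}Q)$ is the change of argument \eqref{eq:winding} along the loop, for the sections attached to $\pp(\ell_0)$. Along $\ell_1$, these are uniformly close to the sections attached to $\pp(\ell_1)$. Therefore
\begin{equation}\label{eq:strip}
2\pi\ind(f,\operatorname{int}Q)=(\omega-\vartheta)(\ell_1)-(\omega-\vartheta)(\ell_0),
\end{equation}
because both sides lie in $2\pi\Z$ and differ by less than $2\pi$ when $Q$ is thin. To get \eqref{eq:cell}, it remains to prove
\begin{equation}\label{eq:monotone}
(w-\vartheta)(\ell_1)\geq(w-\vartheta)(\ell_0).
\end{equation}

Apply Proposition~\ref{prop:approx} to leaves $\lambda_j$ of $Q$, and also to the leaves $f(\lambda_j)$. The angles $\theta_j$ are the same on both sides, because $f$ preserves bending. We obtain a finite chain of pairs, starting at $\pp(\ell_0)$ and ending arbitrarily close to $\pp(\ell_1)$. With $P_j=R_1\cdots R_j$, its first members are
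$$\cdots\longrightarrow P_{j-1}(D_0,\widehat\lambda_{j-1})\longrightarrow P_{j-1}(D_0,\widehat\lambda_j)\longrightarrow P_j(D_0,\widehat\lambda_j)\longrightarrow\cdots.$$
The steps alternate between two kinds. A \emph{slide} keeps both disks and replaces both arcs by subarcs. A \emph{rotation} turns both marked disks by $\theta_j$.

After moving the geodesics slightly, we may assume that every slide moves all four endpoints. After applying a M\"obius map close to the identity to all second members, we may assume that the finitely many pairs used below are regular. The function $w-\vartheta$ is constant near each of the regular pairs $\pp(\ell_0)$ and $\pp(\ell_1)$. So it suffices to show that no step decreases it.

A rotation by $\theta$ decreases $\vartheta$ by $2\theta$, so Lemma~\ref{lem:rotation} applies. Consider a slide from $\pp$ to $\mathbf q$, and let $\pp_x,\pp_y$ be the pairs given by the short arcs removed at the two ends. Apply Lemma~\ref{lem:flux}(2) to $\pp_x,\mathbf q,\pp_y$ and the reverse of $\pp$, whose flux is $-2\pi-w(\pp)$. Together with Lemma~\ref{lem:flux}(1), this gives
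$$w(\pp)\leq w(\mathbf q)+W(\pp_x,h)+W(\pp_y,h),$$
for any orientation-preserving homeomorphism $h$ between the short arcs. The last two terms are the small change in $\arg M_{11}$ and the negative of the small change in $\arg M_{22}$. Their sum is $\vartheta(\pp)-\vartheta(\mathbf q)$. This proves \eqref{eq:monotone}.

\smallskip
\emph{Step 6: summation.} Take the strips so thin that $D(z)$ and $D'(f(z))$ each vary by less than $\eta/3$ over a strip, in the Hausdorff distance. Call a cell \emph{inner} if all its closed disks $\overline{D(z)}$ lie in $O$. The union of the disks of a cell is connected. So any other cell either has all its closed disks outside $\overline O$, or has one meeting $\partial O$. In the second case, $\overline{D(z)}$ and $\overline{D'(f(z))}$ are disjoint for every $z$ in the cell.

It follows that the fixed points in $\Omega\cap O$ are exactly those in inner cells. Sum \eqref{eq:cell} over the inner cells. An edge between two of them contributes $n(\ell)+n(-\ell)=0$. An edge between an inner cell and another cell contributes $0$ by \eqref{eq:inactive}. Hence $\ind(f,\Omega\cap O)\geq0$.
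\end{proof}

\section{Injectivity}\label{sec:injectivity}

Let $\Gamma,\Gamma'\in\cQC(\Gamma_0)$ have the same image under $\Phi$, and assume that both are non-Fuchsian if $\Sigma_\bb=\Sigma$. By \eqref{eq:bers}, we must show that their marked conformal structures agree on all of $\Sigma$.

\subsection{Reductions}\label{sec:reductions}
Suppose first that $\Sigma_\bb\neq\emptyset$ and that one of the groups, say $\Gamma$, is Fuchsian. Then $\Sigma_\bb\neq\Sigma$, so $\Sigma$ is disconnected and $\Omega(\Gamma)$ consists of two invariant disks. The bending on $\Sigma_\bb$ vanishes for $\Gamma$, hence for $\Gamma'$, so $\Lambda'$ is a round circle too. For such groups $\II=\mm$. The data on the other component then show that the conjugacy is M\"obius on $\Lambda$, and the two structures coincide.

In all other cases, let $F$ be given by Proposition~\ref{prop:conjugacy}. By Proposition~\ref{prop:generic}, for almost every $g$ the fixed set of $gF$ is a compact subset of $\Omega(\Gamma)$. It meets finitely many components, and
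$$\sum_\Omega\ind(gF,\Omega)=2.$$
Every term is non-negative, by holomorphy and Propositions~\ref{prop:metric}(1) and~\ref{prop:bending}. So no term is at least $3$.

By Proposition~\ref{prop:metric}(2), on each component $\Omega$ over $\Sigma_\II$ the isometry $\psi$ is induced by a M\"obius map $g_\Omega\colon\Omega\to\Omega'$. This map agrees with $F$ on $\partial\Omega$, so it is equivariant. It satisfies $r'\circ g_\Omega=\psi\circ r$, so it is equivariantly homotopic to $F|_\Omega$. Thus the conformal structures agree on $\Sigma_\II$.

If $\Sigma_\bb=\emptyset$ we are done. Otherwise we move $\Sigma_\II$ into $\Sigma_\mm$ and choose $F$ again. From now on both groups are non-Fuchsian, and on each component $F$ is conformal or preserves bending.

\subsection{Translation lengths}
Write $\gamma'=F\gamma F^{-1}$, and let $L$ denote translation length. Let $\cU$ be the set of pairs $(x,y)$ of distinct points of $\Lambda$ satisfying two conditions: the geodesic from $x$ to $y$ meets the interior of the convex hull of $\Lambda$, and the geodesic from $F(x)$ to $F(y)$ meets the interior of the convex hull of $\Lambda'$.

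\begin{lemma}\label{lem:dense}
The set $\cU$ is open and dense in $\Lambda\times\Lambda$.
\end{lemma}

\begin{proof}
Each condition defines an open invariant set. By topological transitivity and symmetry, it suffices to show that the first is nonempty.

The set $\Lambda$ is not contained in finitely many circles. Otherwise a nonempty open subset of $\Lambda$ would lie in one circle, and expanding it by a loxodromic element would show that $\Gamma$ is Fuchsian. So $\Lambda$ contains five points, no four of which lie on a circle. By Radon's theorem in the Klein model, the segment joining two of them crosses the interior of the triangle spanned by the other three. The crossing point is interior to the convex hull.
\end{proof}

\begin{lemma}\label{lem:lengths}
If $\gamma\in\Gamma$ is loxodromic and its pair of fixed points lies in $\cU$, then $L(\gamma)=L(\gamma')$.
\end{lemma}

\begin{proof}
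Otherwise we may assume, by symmetry, that $\kappa=L(\gamma')/L(\gamma)>1$. Use coordinates in which both $\gamma$ and $\gamma'$ attract to $0$ and repel from $\infty$. Equivariance gives $|F(z)|\leq K|z|^\kappa$ for some constant $K$.

The ratio $\sup_D|z|/\inf_D|z|$ is bounded over all disks $D$ disjoint from $\Lambda$. If it were not, we could rescale by powers of $\gamma$ and pass to a limit. This would give a disk disjoint from $\Lambda$ with $0$ and $\infty$ on its boundary. The axis of $\gamma$ would then lie in a support plane, contrary to the definition of $\cU$. The same bound holds for $\Lambda'$.

Choose three distinct points $x_1,x_2,x_3$ in the $\Gamma$-orbit of the attracting point of $\gamma$. After conjugating $\Gamma'$, we may assume that $F$ fixes them. Let $U_j$ be the disk of small radius $\rho$ about $x_j$. The estimates above hold at each $x_j$, and give $F(\overline{U_j})\subset U_j$. They also show that if $\overline{D(z)}$ meets $\partial U_j$, then all points of $D(z)$ are at distance comparable to $\rho$ from $x_j$, while $D'(F(z))$ lies within $O(\rho^\kappa)$ of $x_j$.

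Fix $\rho$ small, and let $O=S^2-\bigcup_j\overline{U_j}$. By Proposition~\ref{prop:generic}, choose $g$ close to the identity so that $f=gF$ has no fixed point on $\Lambda$. We still have $f(\overline{U_j})\subset U_j$, and $O$ satisfies the hypothesis of Proposition~\ref{prop:bending}. That proposition, with holomorphy on the other components, gives $\ind(f,O)\geq0$. Hence
$$2=\sum_j\ind(f,U_j)+\ind(f,O)\geq3,$$
which is absurd.
\end{proof}

We now recover cross-ratios from lengths, as in the work of Otal \cite{Ota} and Kim \cite{Kim}.

\begin{lemma}\label{lem:mobius}
The map $F|_\Lambda$ is the restriction of an element of $\PSL$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\gamma_2$ be loxodromic, with four distinct fixed points $\gamma_j^\pm$. After lifting to $\mathrm{SL}(2,\C)$, the matrix $\gamma_j^n/\operatorname{tr}\gamma_j^n$ tends to the projection onto the line $\gamma_j^+$ along $\gamma_j^-$. Taking the trace of the product gives
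$$\tfrac12\big(L(\gamma_1^n\gamma_2^n)-L(\gamma_1^n)-L(\gamma_2^n)\big)\longrightarrow\log\left|\frac{(\gamma_1^+-\gamma_2^-)(\gamma_2^+-\gamma_1^-)}{(\gamma_1^+-\gamma_1^-)(\gamma_2^+-\gamma_2^-)}\right|.$$
The fixed points of $\gamma_1^n\gamma_2^n$ tend to $\gamma_1^+$ and $\gamma_2^-$. Suppose that $(\gamma_1^+,\gamma_1^-)$, $(\gamma_2^+,\gamma_2^-)$ and $(\gamma_1^+,\gamma_2^-)$ lie in $\cU$. Then Lemma~\ref{lem:lengths} shows that $F$ preserves the absolute cross-ratio on the right.

Such quadruples are dense in $\Lambda^4$ by Lemma~\ref{lem:dense}, so $F|_\Lambda$ preserves all absolute cross-ratios. If we send a point of $\Lambda$ and its image to $\infty$, it becomes a Euclidean similarity. Hence it extends to a M\"obius or anti-M\"obius map $g$.

Since $\Sigma_\bb\neq\emptyset$, some face is sent by $F$ to a face. Let $D,D'$ be their disks. The disks $g(D)$ and $D'$ have the same boundary circle, and both are disjoint from $\Lambda'$. They are equal, because $\Gamma'$ is not Fuchsian. As $F$ preserves the cyclic order of the vertices, $g$ preserves orientation.
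\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \S\ref{sec:reductions} and Lemma~\ref{lem:mobius}, we may assume that $\Gamma'=\Gamma$ and that $F$ is the identity on $\Lambda$. Let $\Omega$ be a component over $\Sigma_\bb$. Each of its faces is sent to a face with the same vertices in the same cyclic order, hence to itself. So $F(\Omega)=\Omega$. Each leaf is sent to a leaf with the same endpoints.

Thus, for $z\in\Omega$, the points $r(z)$ and $r(F(z))$ lie in a common flat piece or bending line of the dome. The geodesic segments between them give an equivariant homotopy from $r$ to $r\circ F$ inside the dome. Since $r$ induces a homotopy equivalence of the quotients, $F$ is homotopic to the identity on $\Omega/\Gamma_\Omega$. The marked conformal structures therefore agree on $\Sigma_\bb$ as well. This proves injectivity.

The map $\Phi$ is continuous, its domain and target are manifolds of the same dimension, and the non-Fuchsian structures form an open set. Invariance of domain completes the proof.
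\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:image}]
Part (2) is Theorem~\ref{thm:main} together with the description of the image in \cite{BaO}. For (1), it suffices to show that $\Phi$ is proper, since $\cT(\Sigma)$ is connected.

Suppose that the induced metric on a component stays in a compact subset of Teichm\"uller space. Then the lengths of its closed geodesics are bounded below. The dome covers this component, and it has no cusps because $\Lambda$ has no isolated points. So its injectivity radius is bounded below. By Theorem~\ref{thm:sullivan}, the conformal structure stays at bounded Teichm\"uller distance from the induced metric. Properness follows from \eqref{eq:bers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasicircle}]
Let $\Omega^\pm$ be the components of $S^2-\Lambda$, and let $j^\pm,j'^\pm$ be the maps of Theorem~\ref{thm:sullivan}. The quasi-conformal maps $(j'^\pm)^{-1}\circ\psi^\pm\circ j^\pm$ have the same boundary values, so they fit together into a homeomorphism $F$ of $S^2$. It is isometric on $\Omega^+$ and $\Omega^-$, and it is quasi-conformal because quasicircles are removable.

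Quasicircles have zero area. By Proposition~\ref{prop:generic}, we have $\ind(gF,\Omega^+)+\ind(gF,\Omega^-)=2$ for almost every $g$. By Proposition~\ref{prop:metric}, both $\psi^+$ and $\psi^-$ are then induced by elements of $\PSL$. These agree on $\Lambda$, so they are equal.
\end{proof}

\end{document}
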